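\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\let\phi\varphi
\let\epsilon\varepsilon
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Kb}{\bar K}
\newcommand{\hh}{\hat h}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Lehmer's problem for Drinfeld modules\\ with a large constant field}
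\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $\phi$ be a Drinfeld $\Fq[t]$-module of rank $r$ and generic characteristic over a global function field. Denis conjectured that a non-torsion point of degree $d$ has canonical height at least $c/d$. We prove the lower bound $c/d^{1+\epsilon}$ whenever $q$ exceeds an explicit number depending only on $r$ and $\epsilon$. Nothing is assumed about the endomorphisms of $\phi$, about its reductions, or about the point.

The proof encodes the ramification of the point in a norm on the motive of $\phi$. It shows that a counterexample would ramify like a division point, and that this is incompatible with its height.
\end{abstract}

\tableofcontents

\section{Introduction}

On a Drinfeld module, as on the multiplicative group or an elliptic curve, the standard points of small height are the division points of a fixed point. Kummer theory \cite{Pi} shows that their degree is about as large as it can be, and the local Kummer theory of Mornev and Pink \cite{MP} describes how inertia acts on them. Lehmer's problem asks whether \emph{every} non-torsion point has as large a degree as a division point of the same height. This article answers the question up to an exponent that tends to zero as the constant field grows.

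\medskip
Put $A=\Fq[t]$, and let $\phi$ be a Drinfeld $A$-module of rank $r$ and generic characteristic over a global function field $K$. Denis \cite{Den} constructed its canonical height $\hh$ and conjectured that $\hh(\alpha)\ge c/[K(\alpha):K]$ for all non-torsion points $\alpha\in\Kb$. Our main result is the following (see Theorem~\ref{Main}). \emph{Suppose that $0<\epsilon\le1$ and}
\begin{equation}\label{BigQ}
q\ \ge\ (200\,r/\epsilon)^{80/\epsilon}.
\end{equation}
\emph{Then there is a constant $c>0$ such that every non-torsion point $\alpha\in\Kb$ satisfies}
\begin{equation}\label{Bound}
\hh(\alpha)\ \ge\ \frac{c}{[K(\alpha):K]^{1+\epsilon}}.
\end{equation}
Division points show that no exponent below $1$ is possible. Condition \eqref{BigQ} involves neither $K$ nor the coefficients of $\phi$, and the characteristic is arbitrary. Thus in each rank the optimal exponent tends to $1$ as $q\to\infty$, uniformly over all Drinfeld modules (see Corollary~\ref{Exponent}). We do not obtain $\epsilon=0$, and the method gives nothing for small $q$. The numbers in \eqref{BigQ} have not been optimized.

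\medskip
To describe the proof, suppose that $\alpha$ has height below $q^{-m}$ and degree $d$ well below $q^m$. Let $M=\Kb[\tau]$ be the motive of $\phi$, and $M_m$ the space of elements of degree $<m$. Evaluation at $\alpha$ is a point of the dual of $M_m$. We construct auxiliary polynomials on this space, whose dimension grows like $\log d$. This is affordable because $M_m$ carries natural norms for which
\begin{equation}\label{IntroDeg}
-\deg M_m\ \lesssim\ \frac{m}{r(q-1)}
\end{equation}
(see Proposition~\ref{Norms}). The denominator $q-1$ is the source of \eqref{BigQ}.

\medskip
The ramification of $K(\alpha)/K$ appears in the poles of the derivative of $\alpha$. We use these poles to modify the norms on $M_m$, and we let $N$ be the span of the elements that still have small height. A slope inequality shows that, in most directions orthogonal to $N$, the leading forms of all auxiliary polynomials of high multiplicity must vanish. This is a geometric property, so unlike smallness of height it survives arbitrary Frobenius twists. We deduce that
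\begin{equation}\label{IntroKey}
\{f\in M\mid \tau^jf\in N\text{ for all }j\in\CJ\}
\end{equation}
has large dimension for every set $\CJ$ of boundedly many exponents up to a fixed fraction of $m$ (see Theorem~\ref{Key}).

\medskip
Different choices of $\CJ$ then give different information. Consecutive exponents show that $N$ generates a $\Kb[t]$-submodule of finite colength in $M$. Widely spaced exponents show that almost all the ramification comes from the part of the quotient on which $t$ has constant eigenvalues (see Proposition~\ref{Resultant}). Exponents in an arithmetic progression relate this part to torsion points, to which the open image theorem applies. The outcome is an endomorphism $a$ of $\phi$ such that $a(\alpha)$ still has very small height, while its derivative has few poles. In this sense $\alpha$ ramifies like an $a$-division point. A determinant involving the derivative of $a(\alpha)$ then violates the product formula.

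\medskip
Let us compare this with earlier work. Denis \cite{Den} adapted the method of Dobrowolski \cite{Dob} to separable points of the Carlitz module. Demangos \cite{Dem} treated modules with many supersingular primes, and Ghioca \cite{Gh} gave polynomial bounds under a local condition on the point. Bosser and Galateau \cite{BG} improved the estimates in the case of complex multiplication, treated purely inseparable points when there is a supersingular prime, and proved a polynomial bound for arbitrary Drinfeld modules. Over number fields Mello \cite{Me1,Me2} recently obtained the exponent $1+o(1)$ from a single prime at which the map lifts Frobenius. In these works an exponent close to $1$ for general points rests on such a lift. A Drinfeld module need not have complex multiplication or a supersingular prime \cite{Po}, and our argument uses neither.

Several of our tools are borrowed. The idea of inverting $\tau$ and reading ramification from a module over a twisted polynomial ring was suggested by \cite{MP}, although no theorem of that article is needed. Sections~\ref{SecCones} and~\ref{SecConormal} combine the slope method \cite{Bo} with filtrations in the manner of \cite{FW}, and the factor $1/(m+1)$ in Proposition~\ref{Average} is the one familiar from K-stability \cite{BJ}. Lemma~\ref{Zink} adapts \cite[Prop.~2.17]{RZ}. The digit bases of Section~\ref{SecField} go back to Carlitz and are used in a similar way in \cite{Me1}. The final determinant is of the kind introduced in \cite{SV}.

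\section{The setting}\label{SecSetting}

All logarithms are to the base $q$. We write $y_+:=\max(y,0)$ and $\log^+y:=(\log y)_+$. Let $p$ be the characteristic and $k$ the algebraic closure of $\Fq$ in $\Kb$. For $f\in\Kb[\tau]$, where $\tau$ is the $q$-Frobenius, $\deg f$ is the degree in $\tau$ and $e(f)$ is the coefficient of $\tau^0$. Put $\theta:=e(\phi_t)$ and $E:=\operatorname{End}_{\Kb}(\phi)$.

Up to the value of $c$, inequality \eqref{Bound} is unaffected by isogenies and by a change of the field of definition. We may therefore assume that $E$ is a Dedekind domain \cite[\S4.7]{Go}. If its constant field is larger than $\Fq$, we use that field in place of $\Fq$. This raises $q$ and lowers $r$, so it preserves \eqref{BigQ}. We may further assume that $\phi_t$ is monic, and that $K$ is a separable extension of the field generated by its coefficients with $E\subset K[\tau]$. Then
\begin{equation}\label{NotPth}
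\phi_t\notin K^p[\tau],
\end{equation}
and this persists in finite separable extensions. The inclusion $E\subset K[\tau]$ is a Drinfeld $E$-module of rank $r':=r/[E:A]$.

\medskip
Normalize the absolute values of $F:=\Fq(\theta)$ by $\log|y|_v=-\deg(v)\ord_v(y)$. The letter $w$ runs over their extensions to $\Kb$. We give each fiber its $\Aut(\Kb/F)$-invariant probability measure and write $\int$ for the integral over all $w$. Thus $\int\log|y|_w=0$ for $y\ne0$, and the Weil height is $h(y)=\int\log^+|y|_w$. The \emph{infinite} places, where $|\theta|_w=q$, have total measure $1$, and $\int_\fin$ is the integral over the others. Degrees of divisors and vector bundles on the curve of a finite extension $L/F$ are taken over $\Fq$ and divided by $[L:F]$. Let $\kappa(L)$ be the degree of a canonical divisor in this normalization.

Implied constants depend only on $\phi$, $K$ and $\epsilon$. Let $S_0$ be the set of $w$ above a finite set of places of $K$ that contains the poles of the coefficients of $\phi_t$. We will enlarge it a few times, independently of the point under study. The symbol $O_w(1)$ denotes a bounded quantity that is zero for $w\notin S_0$.

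The local heights $\hh_w(y):=\lim_j q^{-rj}\log^+|\phi_t^j(y)|_w$ satisfy $\hh=\int\hh_w$, the ultrametric inequality, and
$$\hh_w(y)=\log^+|y|_w+O_w(1),\qquad \hh_w(a(y))=q^{\deg a}\,\hh_w(y)\quad\text{for }a\in E\smallsetminus\{0\}.$$

\begin{Lem}\label{Unif}
Let $w$ be an infinite place.
\begin{enumerate}
\item All torsion points lie in one finite extension $K'_w$ of the completion of $K$.
\item For $|y|_w\le1$ we have $\hh_w(y)=O(|y|_w^r)$.
\item If $\hh_w(y)\le q^{-rn}$, then $y$ is within distance $O(q^{-n})$ of a torsion point.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), adjoin the periods of $\phi$. Part (b) holds because $|\phi_t(y)|_w=q|y|_w$ near $0$. In (c) the element $\phi_t^n(y)$ is bounded, so it equals $\exp_\phi(u)$ with $u$ bounded. Then $y-\exp_\phi(u/\theta^n)$ is torsion.
\end{proof}

By Pink and R\"utsche \cite{PR}, the image of $\Aut(\Kb/K)$ in $\prod_\Fp\GL_{r'}(E_\Fp)$, acting on the torsion points, is open. Here $\Fp$ runs over the maximal ideals of $E$. By Lemma~\ref{Unif}(a) the torsion field has a finite constant field. Hence:

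\begin{Thm}\label{Open}
The image of $\Gamma^\circ:=\Aut(\Kb/Kk)$ in $\prod_\Fp\GL_{r'}(E_\Fp)$ is open.
\end{Thm}

By an \emph{adelic space} we mean a finite dimensional $\Kb$-vector space $V$ with ultrametric norms $\|\ \|_w$. We require that, in some basis, these are equivalent to the maximum norm, are equal to it above almost all places of $K$, and are Galois equivariant over a finite extension of $K$. Put $h(u):=\int\log\|u\|_w$ and $\deg V:=-h(u_1\wedge\dots\wedge u_m)$ for any basis $u_1,\dots,u_m$. Subspaces, quotients and duals are again adelic spaces, and the degree is additive in exact sequences. The absolute Siegel lemma of Roy and Thunder \cite{RT} says that for every $\epsilon'>0$ there is a basis with
\begin{equation}\label{Siegel}
h(u_1)+\dots+h(u_m)\ \le\ -\deg V+\epsilon'.
\end{equation}
They state it for norms that come from a vector bundle over a finite extension. Such norms approximate ours arbitrarily well.

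\medskip
From now on we assume \eqref{BigQ} and set
$$\delta:=\frac\epsilon{10},\qquad \eta:=\frac{\delta}{100r},\qquad \rho:=\frac\eta{r^2},\qquad \ell:=\frac{2r}{\eta^2}.$$
Since $3\ell^2/(r\rho\delta)=12\cdot10^{16}r^8\epsilon^{-6}$, we have
\begin{equation}\label{Params}
q^\delta\ \ge\ \frac{3\ell^2}{r\rho\delta}\qquad\text{and}\qquad q-1\ \ge\ \frac{7r}\eta.
\end{equation}

\section{Norms on the motive}

The motive $M:=\Kb[\tau]$ is a $\Kb[t]$-module through $t\cdot f:=f\phi_t$. It is free with basis $1,\tau,\dots,\tau^{r-1}$, and determinants of $r$-tuples refer to this basis. The elements $b_{rj+i}:=\tau^i\phi_t^j$ with $0\le i<r$ are monic of degree $rj+i$. So $b_0,\dots,b_{j-1}$ is a $\Kb$-basis of $M_j:=\{f\mid\deg f<j\}$. We write $|\ |_w$ for the Gauss norm on $\Kb[t]$ and on $M=\Kb[t]^r$.

Let the superscript $(j)$ raise coefficients to the power $q^j$. In coordinates we have $\tau f=\Phi f^{(1)}$, where the matrix $\Phi$ over $K[t]$ is integral outside $S_0$ and has determinant $\pm(t-\theta)$. Also $e(u\cdot f)=u(\theta)e(f)$ for $u\in\Kb[t]$, so
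\begin{equation}\label{Markov}
\log|e(f)|_w\ \le\ \log|f|_w+\tfrac{\deg f}{r}\log^+|\theta|_w.
\end{equation}

\begin{Prop}\label{Norms}
After a finite separable extension of $K$ there are nonsingular matrices $\Psi_v$ over $K[t]$, one for each place $v$ of $K$ and equal to $1$ outside $S_0$, such that the norms $\|f\|_w:=|\Psi_vf|_w$ for $w|v$ have the following properties.
\begin{enumerate}
\item $\log\|f\|_w=\log|f|_w+O_w(1)$ for $f\ne0$.
\item $\log|f(y)|_w\le\log\|f\|_w+q^j\hh_w(y)$ for $f\in M_j$ and $y\in\Kb$.
\item $|\det(f_1,\dots,f_r)|_w\le\prod_i\|f_i\|_w$, and $h(f)\ge0$ for $f\ne0$.
\item $-\deg M_j\le(1+\delta)\frac{j}{r(q-1)}+O(1)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Using $\Phi$ and its adjugate we find $\log|\tau f|_w=q\log|f|_w+O_w(1)$. Hence the limit $\|f\|^*_w:=\lim_l|\tau^lf|_w^{1/q^l}$ exists and satisfies (a) and $\|\tau f\|_w^*=(\|f\|_w^*)^q$. We first treat these norms.

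Since $\log^+|b_i(y)|_w=q^i\hh_w(y)+O_w(1)$, inequality (b) holds for the Gauss norm up to $O_w(1)$. Apply it to $\tau^lf$, divide by $q^l$, and let $l\to\infty$. Both assertions of (c) hold for the Gauss norm and pass to the limit in the same way, because $|\det\Phi|_w\ge1$.

For (d) consider the exact sequence $0\to\tau M_j\to M_{j+1}\xrightarrow{e}\Kb\to0$. The subspace has degree $q\deg M_j$. By \eqref{Markov} the quotient has degree at most $j/r+O(1)$. Therefore
$$-\deg M_j\ \le\ q^{-1}\bigl(-\deg M_{j+1}+j/r+O(1)\bigr).$$
As $\deg M_j=O(j)$ by (a), iteration gives $-\deg M_j\le\frac{j}{r(q-1)}+O(1)$.

It now suffices to find $\Psi_v$ with $1\le\|f\|_w/\|f\|_w^*\le1+\epsilon'$ on $S_0$, for a sufficiently small $\epsilon'>0$. We have $|\tau^lf|_w^{1/q^l}=|\Psi f|_w$ for $\Psi:=(\Phi\Phi^{(1)}\cdots\Phi^{(l-1)})^{(-l)}$. For large $l$, a scalar multiple of $\Psi$ has the required property at $w$. A small perturbation does not change the norm and makes the coefficients separable over $K$. Do this for one $w$ above each of the finitely many places in question, pass to a Galois extension containing the coefficients, and define the remaining matrices by conjugation.
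\end{proof}

The field $K$ and these norms are now fixed. For each place $v$ of $K$, the unit ball of $M_j\cap K[\tau]$ is a lattice over the valuation ring $\CO_v$. Any basis of it is orthonormal for all $w|v$.

\section{The field generated by a small point}\label{SecField}

From here until the proof of Theorem~\ref{Main}, let $n$ be a sufficiently large integer and $m:=rn$. We suppose that $\alpha$ is a non-torsion point such that, with $L:=K(\alpha)$ and $d:=[L:K]$,
\begin{equation}\label{Hyp}
d\ \le\ q^{(1-4\delta)m}\qquad\text{and}\qquad \hh(\alpha)\ \le\ q^{-m}/m .
\end{equation}
We will reach a contradiction. Put $\alpha_j:=\phi_t^j(\alpha)$, and define $\Lambda_w\ge1$ by $\log\Lambda_w:=q^m\hh_w(\alpha)$. Then $\int\log\Lambda_w\le1/m$.

\begin{Lem}\label{RR}
Let $L_0\subset L_1$ be finite extensions of $F$. Let $\mathcal W$ be a vector bundle on the curve of $L_0$ with generic fiber $L_1$, whose local sections satisfy $\log|y|_w\le c_w$ for some integrable function $c_w$ of the places of $L_1$. Then
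$$\kappa(L_1)\ \le\ \kappa(L_0)+2\int c_w-\frac{2\deg\mathcal W}{[L_1:L_0]}.$$
\end{Lem}

\begin{proof}
The bundle $\mathcal W$ is a subsheaf of full rank in the direct image of a line bundle of degree at most $\int c_w$. Compare the Euler characteristics by Riemann--Roch.
\end{proof}

\begin{Prop}\label{Genus}
We have $\kappa(L)\le(1-3\delta)n+O(1)$, and $L/K$ is separable.
\end{Prop}

\begin{proof}
Let $m_0:=\lceil\log d\rceil$. For each $v$ choose a basis $f_0,\dots,f_{m_0-1}$ of the unit ball of $M_{m_0}\cap K[\tau]$ with $\deg f_j=j$, taking $f_j=b_j$ outside $S_0$. For $0\le i<d$ with $q$-adic digits $i_j$, the ordinary polynomial $P_i:=\prod_jf_j(X)^{i_j}$ has degree $i$. The lattices spanned by the $P_i(\alpha)$ define a bundle $\mathcal W$ as in Lemma~\ref{RR}, with $c_w=qd\,\hh_w(\alpha)$. Looking at leading coefficients we get
$$\deg\mathcal W\ =\ \sum_{j<m_0}\deg(M_{j+1}/M_j)\sum_{i<d}i_j .$$
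Here $\deg(M_{j+1}/M_j)=O(1)$ and $\sum_{i<d}i_j=d(q-1)/2+O(q^j)$. Hence $2\deg\mathcal W/d=(q-1)\deg M_{m_0}+O(1)$. Proposition~\ref{Norms}(d) yields $\kappa(L)\le(1+\delta)m_0/r+O(1)$, which gives the first claim.

If $L/K$ is inseparable, then $K\subset L^p$. So $\mathrm d\alpha\ne0$ and $\mathrm d\alpha_n=\theta^n\mathrm d\alpha$. The pole order of a differential $\mathrm dy$ is at most twice that of $y$. Using $\alpha$ at the finite places and $\alpha_n$ at the infinite ones, we obtain $\kappa(L)\ge n-2h(\alpha)-2h(\alpha_n)=n-O(1)$. This contradicts the first claim.
\end{proof}

Let $S$ consist of $S_0$ and all $w$ whose restriction to $L$ is ramified over $K$. By the Hurwitz formula, the corresponding reduced divisor of $L$ has degree $O(m)$.

\begin{Prop}\label{Gonality}
The constant field of $L$ has degree $d_0=O(1)$ over $\Fq$, and every $u\in L\smallsetminus k$ satisfies $1/h(u)=O(1)$.
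\end{Prop}

\begin{proof}
Write the Vandermonde determinant in terms of the monic polynomials $\prod_jb_j(X)^{i_j}$. For all $y_1,\dots,y_d\in\Kb$ this gives
$$\sum_{i<j}\log|y_i-y_j|_w\ \le\ d\sum_i\hh_w(y_i)+dm\,O_w(1).$$
Let $z_1,\dots,z_d$ be the conjugates of $\alpha$, and put $\varrho:=q^{-\lceil(1-4\delta)n\rceil}$. At finite places take $y_i=z_i$. At infinite places take $y_i$ within distance $\varrho$ of $z_i$ such that $|y_i-y_j|_w=\max(|z_i-z_j|_w,\varrho)$ for $i\ne j$. Then $\hh_w(y_i)\le\hh_w(z_i)+O(1/d)$ by Lemma~\ref{Unif}(b). Integrate, and subtract the product formula for the discriminant. At any fixed infinite place we get
$$\sum_{i<j}\log^+\frac{\varrho}{|z_i-z_j|_w}\ =\ O(dm),$$
because the left side depends only on the place of $K$ below $w$. So only $O(d)$ pairs of conjugates are within distance $O(q^{-n})$ of each other.

By \eqref{Hyp} and Lemma~\ref{Unif}(c), all but $O(d/m)$ of the $z_i$ are within distance $O(q^{-n})$ of a point of $K'_w$. The conjugates over $K'_w$ of such a $z_i$ lie in the same disc. Thus at least half of the $z_i$ have bounded degree over $K'_w$. In other words, on a set of infinite places whose measure is bounded below, the local degree of $L$ over $F$ divides a fixed integer $j$.

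This bounds $d_0$. At each of these places either $u$ has a pole or the non-zero function $u^{q^j}-u$ has a zero. So $(q^j+1)h(u)$ is bounded below.
\end{proof}

For $s\ne\theta$ put $\chi_w(s):=\log^+|\theta|_w+\log^+|s|_w-\log|\theta-s|_w$. This is non-negative with integral $1+h(s)$. Set $J:=\lfloor\sqrt m\rfloor$.

\begin{Prop}\label{Tiny}
Suppose that $s\in\Kb\smallsetminus k$ has at most $m$ conjugates over $L$ and that $h(s)\le q^{-J}$. Then $\int_S\chi_w(s)=O(m^2q^{-J})$.
\end{Prop}

\begin{proof}
Let $Q\ge1$ be the least power of $p$ such that $u:=s^Q$ is separable over $L$. Some coefficient of the minimal polynomial of $u$ is non-constant, and it has height at most $mQh(s)$. So $1/Q=O(mq^{-J})$ by Proposition~\ref{Gonality}. In particular $Q>1$, so $u$ is not a $p$-th power in $L_1:=L(u)$.

Thus $u$ defines a separable map to $\mathbb P^1$, whose ramification divisor has degree $\kappa(L_1)+2h(u)$. Lemma~\ref{RR}, applied to the powers of $u$, gives $\kappa(L_1)\le\kappa(L)+2m\,h(u)$. Since $\mathrm d(\theta^Q)=0$, a contact of order $i$ between $u$ and $\theta^Q$ at a place of $L_1$ contributes at least $i-1$ to the ramification divisor. Summing over $S$ we obtain
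$$Q\int_S\chi_w(s)\ \le\ (2m+2)\,Q\,h(s)+O(m),$$
and the claim follows.
\end{proof}

\section{Obstruction cones}\label{SecCones}

This section is purely geometric. Let $V$ be a $\Kb$-vector space of dimension $m$, let $Z\subset V$ be finite, and let $x\in Z$. Let $R_D$ be the space of polynomial functions of degree $\le D$ on $V$, and $R_{D,T}$ the subspace of those vanishing to order $\ge T$ at every point of $Z$. Let $P_T$ denote the homogeneous part of degree $T$ of $u\mapsto P(x+u)$.

\begin{Def}
For $\lambda>0$ the \emph{obstruction cone} $B_\lambda=B_\lambda(Z,x)\subset V$ is the common zero locus of the forms $P_T$, for all $P\in R_{D,T}$ with $T>\lambda D$.
\end{Def}

It increases with $\lambda$. We say that $Z$ is \emph{an orbit} if $V$ has a $K$-structure, $x$ is separable over $K$, and $Z$ is the set of its conjugates. The spaces $R_{D,T}$ are then defined over $K$.

\begin{Prop}\label{Cones}
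\begin{enumerate}
\item If $\pi\colon V\to V'$ is semilinear for an automorphism $\sigma$ of $\Kb$, then $\pi(B_\lambda(Z,x))\subset B_\lambda(\pi Z,\pi x)$.
\item $B_\lambda+B_{\lambda'}\subset B_{\lambda+\lambda'}$.
\item If $Z$ is an orbit and $\lambda<1$, then $\dim B_\lambda\le\log|Z|/\log(1/\lambda)$.
\end{enumerate}
\end{Prop}

\begin{proof}
For (a), pull back a polynomial $P$ on $V'$ to $\sigma^{-1}\circ P\circ\pi$.

For (b), take $u\in B_\lambda$, $u'\in B_{\lambda'}$ and $P\in R_{D,T}$ with $T>(\lambda+\lambda')D$. The part of $P_T(u+u')$ of bidegree $(i,T-i)$ equals $P'_i(u)$, where $P'\in R_{D,i}$ is the Hasse derivative of $P$ of order $T-i$ in the direction $u'$. So it vanishes if $i>\lambda D$. By symmetry it vanishes if $T-i>\lambda'D$, and one of the two conditions holds.

For (c), put $j:=\dim B_\lambda$ and suppose that $|Z|\lambda^j<1$. A general linear map $\pi\colon V\to\Kb^j$ defined over $K$ is surjective on $B_\lambda$. Counting conditions, for large $D$ we find a non-zero polynomial $P$ over $K$ of degree $\le D$ on $\Kb^j$ that vanishes to order $>\lambda D$ on $\pi Z$. Its order $T$ is the same at all points of $\pi Z$. So $P_T\ne0$, while $P_T$ vanishes on $\pi(B_\lambda)=\Kb^j$ by (a). This is absurd.
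\end{proof}

Now let $Z$ be an orbit, and fix a set $\Gamma\subset\Aut(\Kb/K)$ that maps bijectively to $Z$ under $\gamma\mapsto\gamma x$. Given a subspace $W\subset V$, choose a basis $u_1,\dots,u_m$ of $V$ such that $u_1,\dots,u_j$ span $W$. For $\nu\in\mathbb N^m$ and $\gamma\in\Gamma$, let $c_{\nu,\gamma}(P)$ be the coefficient of $X^\nu$ in $P(\gamma x+\sum_iX_i\gamma u_i)$.

Order the pairs $(\nu,\gamma)$ first by increasing $|\nu|$, then by decreasing $\nu_1+\dots+\nu_j$, then lexicographically in $\nu$, and last by $\gamma$. The \emph{leading pair} of $P\ne0$ is the first one with $c_{\nu,\gamma}(P)\ne0$. The set $\mathcal L_D$ of leading pairs of elements of $R_D$ has cardinality $\dim R_D$. Put
$$s_D(W)\ :=\ \frac1{D\dim R_D}\sum_{(\nu,\gamma)\in\mathcal L_D}(\nu_1+\dots+\nu_j).$$

\begin{Prop}\label{Average}
The number $s_D(W)$ does not depend on the basis and increases with $W$. If $W\cap B_\lambda$ has codimension $c$ in $W$, then
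$$\liminf_{D\to\infty}s_D(W)\ \ge\ \frac{c\lambda}{m+1}.$$
\end{Prop}

\begin{proof}
Consider the $P\in R_{D,T}$ whose part of degree $T$ at each $\gamma x$ has degree $<y$ on every translate of $\gamma W$. Their codimension in $R_{D,T}$ is the number of pairs in $\mathcal L_D$ with $|\nu|=T$ and $\nu_1+\dots+\nu_j\ge y$. Summing over $T$ and $y\ge1$ proves the first assertion. For the second we may therefore shrink $W$ so that $\dim W=c$ and $W\cap B_\lambda=\{0\}$.

There are then finitely many polynomials over $K$, each in some $R_{D,T}$ with $T>\lambda D$, whose forms $P_T$ have no common zero on $W\smallsetminus\{0\}$. The same holds at every $\gamma x$ for $\gamma W$. Hence the graded ring $\mathcal A:=\prod_{\gamma\in\Gamma}\Kb[X_1,\dots,X_c]$ is a finite module over the subalgebra generated by the restrictions of these forms. By the Chinese remainder theorem, each of the finitely many homogeneous module generators also arises from a polynomial on $V$. So every element of $\mathcal A$ of degree $T$ arises from $R_{D_0,T}$, where $D_0\le T/\lambda+C$ with $C$ independent of $T$.

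For $i\le c$, let $P\in R_{D_0,T}$ give the element $(X_i^T)_\gamma$. Its first monomial at every $\gamma x$ is $X_i^T$, so multiplication by $P^l$ adds $lT$ to the entry $\nu_i$ of any leading pair. Thus at least $\dim R_{D-lD_0}$ pairs in $\mathcal L_D$ have $\nu_i\ge lT$, and
$$\sum_{\mathcal L_D}\nu_i\ \ge\ T\sum_{l\ge1}\dim R_{D-lD_0}\ \sim\ \frac T{D_0}\cdot\frac{D\dim R_D}{m+1}\qquad(D\to\infty).$$
Sum over $i\le c$ and let $T\to\infty$.
\end{proof}

\section{The conormal norm}\label{SecConormal}

We apply the preceding section to the dual $V$ of $M_m$, the point $x\colon f\mapsto f(\alpha)$, and its orbit $Z$. Proposition~\ref{Norms}(b) gives $\|x\|_w\le\Lambda_w$. Note that $e$ is also an element of $V$. We give $R_D$ the supremum norms on the unit balls of $V$. The monomials in an orthonormal basis of $M_m$ are orthonormal, so
\begin{equation}\label{DegR}
\deg R_D\ =\ \frac{D\dim R_D}{m+1}\,\deg M_m.
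\end{equation}

Fix a derivation $\partial\ne0$ of $K$ and extend it to $K^{\rm sep}$. Enlarge $S_0$ so that $\partial$ generates the tangent sheaf outside $S_0$. For $f\in K[\tau]$, let $\partial f$ and $\nabla f$ be obtained by differentiating its coordinates in the bases $(\tau^i)$ and $(b_i)$, respectively. Put
$$\omega_w:=\partial\alpha\ \text{ for finite }w,\qquad \omega_w:=\theta^{-n}\partial\alpha_n\ \text{ for infinite }w.$$

\begin{Lem}\label{Deriv}
For $f\in M_m\cap K[\tau]$ we have
$$|\partial(f(\alpha))-\omega_we(f)|_w\ \le\ q^{O_w(1)}\Lambda_w\max(|f|_w,|\nabla f|_w).$$
\end{Lem}

\begin{proof}
By the Leibniz rule it suffices to treat $f=b_i$. If $r\nmid i$, both terms vanish. Otherwise we must bound $\partial\alpha_j-\theta^j\omega_w$ for $j<n$. For $l<n$ the element $\partial\alpha_{l+1}-\theta\,\partial\alpha_l=(\partial\phi_t)(\alpha_l)$ has absolute value at most $q^{O_w(1)}\Lambda_w$. Use this upwards from $l=0$ if $w$ is finite, and downwards from $l=n-1$ if $w$ is infinite.
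\end{proof}

Put $\beta_w:=|\omega_w|_w/(C_w\Lambda_w)$, where $C_w$ is a sufficiently large constant on $S_0$ and $1$ elsewhere. The \emph{conormal norm} on $M_m$ is
\begin{equation}\label{Conormal}
\|f\|'_w\ :=\ \max\bigl(\|f\|_w,\ \beta_w|e(f)|_w\bigr).
\end{equation}
For $w\notin S$ we have $|\partial\alpha|_w\le\max(1,|\alpha|_w)^2\le\Lambda_w$, so $\beta_w\le1$ and $\|f\|'_w=\|f\|_w$. We thus obtain an adelic space, equivariant under $\Aut(\Kb/L)$. The dual norm on $V$ is $\|u\|'_w=\inf_c\max(\|u-ce\|_w,|c|_w/\beta_w)$, where only $c=0$ is allowed if $\beta_w=0$. We write $h'$ for the heights defined by these two norms.

\begin{Prop}\label{Taylor}
For $P\in R_{D,T}$ and $u\in V$ we have $|P_T(u)|_w\le\|P\|_w\,\Lambda_w^D\,(\|u\|'_w)^T$.
\end{Prop}

\begin{proof}
Let $v$ be the place of $K$ below $w$, and fix a uniformizer $\varpi$ at $v$. As coordinates on $V$ we use a basis $f_1,\dots,f_m$ of the unit ball of $M_m\cap K[\tau]$. Since $R_{D,T}$ is defined over $K$, it has an orthonormal basis with coefficients in $\CO_v$. So we may assume that $P$ has such coefficients, and drop the factor $\|P\|_w$.

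Taylor expansion in $\varpi$ is a ring homomorphism $\iota\colon K^{\rm sep}\to K^{\rm sep}[[Y]]$ that maps $\CO_v$ into $\CO_v[[Y]]$. Let $P^\iota$ be the result of applying it to the coefficients of $P$. This polynomial vanishes to order $\ge T$ at $\iota(x)=x+Yx'+\cdots$, where $x'$ has the coordinates $\partial(f_i(\alpha))/\partial\varpi$. So the part of $P^\iota(x+u)$ of total degree $T$ in $(u,Y)$ is $P_T(u-Yx')$. All coefficients of $P^\iota(x+u)$ have absolute value at most $\Lambda_w^D$. Hence $|P_T|_w\le\Lambda_w^D$ on the group $\{u-yx'\mid \|u\|_w\le1,\ |y|_w\le1\}$.

Both $|f_i|_w$ and $|\nabla f_i|_w$ are at most $q^{O_w(1)}$. So Lemma~\ref{Deriv} gives $\|(\partial\varpi)x'-\omega_we\|_w\le q^{O_w(1)}\Lambda_w$. If $C_w$ is large enough, the group therefore contains all $ce$ with $|c|_w\le\beta_w$. It then contains all $u$ with $\|u\|'_w<1$, and the claim follows by homogeneity.
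\end{proof}

Call a non-zero $f\in M_m$ \emph{small} if $h'(f)\le\rho$. Let $N\subset M_m$ be the $\Kb$-span of the small elements, and $U\subset V$ its annihilator. Both are stable under $\Aut(\Kb/L)$.

\begin{Prop}\label{Slope}
For every $\lambda>0$, the codimension $c$ of $U\cap B_\lambda$ in $U$ satisfies $c\lambda\rho\le3n/q$.
\end{Prop}

\begin{proof}
Choose a basis $u_1,\dots,u_m$ of $V$ satisfying \eqref{Siegel} for $h'$, and let $f_1,\dots,f_m$ be the dual basis. Cramer's rule gives $h'(u_i)+h'(f_i)\le\epsilon'$. Number the basis so that $f_i\notin N$ exactly for $i\le j$. Then $W:=\langle u_1,\dots,u_j\rangle$ contains $U$. Moreover $h'(u_i)\le\epsilon'-\rho$ for $i\le j$, and $h'(u_i)\le\epsilon'$ for all $i$ by Proposition~\ref{Norms}(c).

Filter $R_D$ by leading pairs. The subquotient of index $(\nu,\gamma)\in\mathcal L_D$ is a line, namely the image under $c_{\nu,\gamma}$ of a subspace of $R_{D,|\nu|}$. Its degree is the integral of the logarithm of the operator norm of $c_{\nu,\gamma}$ on that subspace. By Proposition~\ref{Taylor}, the maximum principle and Galois equivariance, this is at most
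$$D/m+\sum_i\nu_ih'(u_i)\ \le\ D/m+D\epsilon'-\rho\,(\nu_1+\dots+\nu_j).$$
Adding up and using \eqref{DegR}, we get $\deg M_m/(m+1)\le1/m+\epsilon'-\rho\,s_D(W)$. Now apply Proposition~\ref{Average} to $U\subset W$, and let $D\to\infty$ and then $\epsilon'\to0$. This yields $c\lambda\rho\le2-\deg M_m$, which is at most $3n/q$ by Proposition~\ref{Norms}(d).
\end{proof}

\begin{Thm}\label{Key}
For every non-empty set $\CJ$ of at most $\ell$ integers in $[0,\delta m]$, the space
$$N_\CJ\ :=\ \{f\in M\mid\tau^jf\in N\text{ for all }j\in\CJ\}\ \subset\ M_m$$
has dimension at least $\delta m$.
\end{Thm}

\begin{proof}
Let $m':=m-\lfloor\delta m\rfloor$. Let $V'$ be the dual of $M_{m'}$, and let $x'$ and $Z'$ be the images of $x$ and $Z$ in it. For $j\in\CJ$ define a semilinear map $\pi_j\colon V\to V'$ by
$$\pi_j(u)(f)\ :=\ u(\tau^jf)^{1/q^j}.$$
It sends evaluation at any point to evaluation at the same point. Hence $\pi_j(B_\lambda)\subset B_\lambda(Z',x')$ by Proposition~\ref{Cones}(a).

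Take $\lambda:=q^{\delta-1}/\ell$, and let $c$ be as in Proposition~\ref{Slope}. Then $\ell c\le3\ell^2n/(\rho q^\delta)\le\delta m$ by \eqref{Params}. A surjective semilinear map does not increase the codimension of a constructible set. So $\sum_j\pi_j(U\cap B_\lambda)$ has codimension at most $\ell c$ in $\sum_j\pi_j(U)$. It lies in $B_{\ell\lambda}(Z',x')$ by Proposition~\ref{Cones}(b). Part (c) of that proposition gives
$$\dim\sum_{j\in\CJ}\pi_j(U)\ \le\ \frac{\log d}{1-\delta}+\delta m\ \le\ (1-2\delta)m.$$
The annihilator of this sum in $M_{m'}$ is contained in $N_\CJ$.
\end{proof}

\section{The module generated by the small elements}

For $f\ne0$ the elements $t^j\cdot\tau^if$ with $j\ge0$ and $0\le i<r$ have each degree $\ge\deg f$ exactly once. So $\Delta(f):=\det(f,\tau f,\dots,\tau^{r-1}f)$ is a non-zero polynomial in $t$ of degree $\deg f$. It satisfies
\begin{equation}\label{DeltaTau}
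\Delta(\tau f)\ =\ \pm(t-\theta)\,\Delta(f)^{(1)}.
\end{equation}

By Theorem~\ref{Key} the space $N_{\{0,\dots,r-1\}}$ is non-zero. Let $m_1<m$ be the largest degree of one of its elements. It follows that $\CN:=\Kb[t]\cdot N$ has finite colength in $M$. Let $g$ be the characteristic polynomial of $t$ on $M/\CN$. This is the monic greatest common divisor of the determinants of all $r$-tuples of small elements. It is fixed by $\Aut(\Kb/L)$ and has degree $<m$. By Proposition~\ref{Norms}(c) and the multiplicativity of the Gauss norm, the heights of its roots add up to at most $r\rho<1$.

Write $g=g_0g_1$, where $g_0$ collects the roots in $k$ and $g_1$ the others. Let $\chi_w$ be the sum of the $\chi_w(s)$ over the roots $s$ of $g_1$. Roots are always counted with multiplicity.

\begin{Prop}\label{Nonconstant}
We have $\int_S\chi_w\le2\eta n+O(1)$.
\end{Prop}

\begin{proof}
By Proposition~\ref{Tiny}, the roots of height $\le q^{-J}$ contribute $O(m^3q^{-J})=O(1)$. Each other root contributes at most $2$. So it suffices to show that there are at most $\eta n$ of them.

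Put $\ell_1:=\lceil r/\eta\rceil$ and $\CJ:=\{iJ+j\mid0\le i<\ell_1,\ 0\le j<r\}$. Theorem~\ref{Key} provides a non-zero $f\in N_\CJ$. Then $g$ divides $\Delta(\tau^{iJ}f)$ for all $i<\ell_1$. No $\theta^{q^l}$ with $l\ge0$ is a root of $g$, since its height is $\ge1$. So \eqref{DeltaTau} shows that $g^{(-iJ)}$ divides $\Delta(f)$. The roots of $g$ with height in $(q^{-J},1)$ thus give as many roots of $\Delta(f)$ with height in $(q^{-(i+1)J},q^{-iJ})$. These $\ell_1$ intervals are disjoint, so the number of such roots is at most $m/\ell_1\le\eta n$.
\end{proof}

Put $\CN_0:=\CN+g_0M$. The characteristic polynomial of $t$ on $M/\CN_0$ is $g_0$. For finite $w$ define
$$\mu_w=\mu_w(\CN_0)\ :=\ -\log\sup_{0\ne f\in\CN_0}\frac{|e(f)|_w}{|f|_w},\qquad\text{so that}\qquad 0\le\mu_w\le-\log|g_0(\theta)|_w.$$
The part of the ramification that $\CN_0$ and $m_1$ do not account for is
$$\Xi_w:=(\log\beta_w-\mu_w)_+\ \text{ for finite }w,\qquad \Xi_w:=(\log\beta_w+m_1/r)_+\ \text{ for infinite }w.$$

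\begin{Prop}\label{Resultant}
We have $\int\Xi_w\le5\eta n+O(1)$.
\end{Prop}

\begin{proof}
Let $\mathbf f=(f_1,\dots,f_r)$ run over the tuples of small elements with $\det\mathbf f\ne0$. Let $D_1<m$ be the largest degree of these determinants. Put $u_{\mathbf f}:=\det\mathbf f/g_0$ and $H_{\mathbf f,w}:=\sum_i\log\|f_i\|'_w$. Since $|g_0|_w=1$, we have $\log|u_{\mathbf f}|_w\le H_{\mathbf f,w}$. We claim that
\begin{equation}\label{Cramer}
\log|u_{\mathbf f}(\theta)|_w\ \le\ (D_1-\deg g_0)\log^+|\theta|_w+H_{\mathbf f,w}-\Xi_w+O_w(1).
\end{equation}
This is clear if $\Xi_w=0$. For $f\in\CN_0$, Cramer's rule gives $u_{\mathbf f}f=\sum_iu_if_i$. Here $g_0u_i$ is the determinant with $f$ in place of $f_i$, and $u_i$ is a polynomial. Applying $e$ and using \eqref{Conormal}, we get
$$\log\bigl(\beta_w|u_{\mathbf f}(\theta)e(f)|_w\bigr)\ \le\ \log\|f\|_w+H_{\mathbf f,w}+\max_i(\deg u_i)\log^+|\theta|_w .$$
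For finite $w$, varying $f$ proves \eqref{Cramer}.

For infinite $w$ we take $f:=g_0\cdot\phi_t^{n_1}$ with $n_1:=\lfloor m_1/r\rfloor$. Then $|f|_w=1$ and $\log|e(f)|_w=\deg g_0+n_1$. So it suffices to show that $\deg u_i\le D_1$. Choose $f^*\in N_{\{0,\dots,r-1\}}$ of degree $m_1$, and write $\phi_t^{n_1}=\sum_{l<r}c_l\cdot\tau^lf^*$ with $c_l\in\Kb(t)$. The degrees $r\deg c_l+m_1+l$ of the summands are distinct, hence at most $rn_1$. Thus $\deg c_l\le0$. As each $\tau^lf^*$ is a $\Kb$-linear combination of small elements, we get $\deg u_i\le D_1$. This proves \eqref{Cramer}.

The polynomials $v_{\mathbf f}:=u_{\mathbf f}/g_1$ have no common factor, and their largest degree is $D_2:=D_1-\deg g$. Since $|g_1|_w\ge1$, they satisfy $\log|v_{\mathbf f}|_w\le H_{\mathbf f,w}$ and
$$\log|v_{\mathbf f}(\theta)|_w\ \le\ D_2\log^+|\theta|_w+H_{\mathbf f,w}-(\Xi_w-\chi_w)_++O_w(1).$$
Their span contains two coprime polynomials, one of degree $D_2$. So among the $t^iv_{\mathbf f}$ with $0\le i\le D_2$ we can choose a basis of the polynomials of degree $\le2D_2$. Consider the determinant of its coefficient matrix. At a finite place replace the column of constant coefficients by the values at $\theta$. At an infinite place replace the column of coefficients of $t^{2D_2}$ by these values divided by $\theta^{2D_2}$. The determinant is unchanged, so the product formula gives
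$$\int(\Xi_w-\chi_w)_+\ \le\ (2D_2+1)\,r\rho+O(1)\ \le\ 3\eta n+O(1).$$
Since $\Xi_w=0$ outside $S$, Proposition~\ref{Nonconstant} finishes the proof.
\end{proof}

\section{Passage to an endomorphism}

We now show that $\mu_w$ is essentially bounded by the valuation of $e(a)$ for a suitable $a\in E$.

For non-zero $a\in A$, evaluation identifies $M/aM$ with $\operatorname{Hom}_{\Fq}(\phi[a],\Kb)$. On this space $\tau$ acts bijectively, by raising values to the power $q$. Call a class \emph{constant} if its values lie in $k$. With $d_0$ as in Proposition~\ref{Gonality}, put
$$\CP\ :=\ \{f\in M\mid\tau^{jd_0}f\in\CN_0\text{ for }0\le j<r\}.$$

\begin{Lem}\label{Zink}
If $a\in A\smallsetminus\{0\}$ is divisible by $g_0$, then $\CP/aM$ is spanned over $\Kb$ by constant classes.
\end{Lem}

\begin{proof}
Let $X\subset\phi[a]\otimes_{\Fq}\Kb$ be the annihilator of $\CN_0$. Let $\sigma$ act on this tensor product by extracting $q^{d_0}$-th roots in the second factor. The annihilator of $\CP$ is $\sum_{j<r}\sigma^jX$. It suffices to show that this space is stable under $\sigma$, for then its reduced echelon basis has coordinates in $k$.

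Choose $\gamma\in\Aut(\Kb/L)$ that acts on $k$ as the $q^{d_0}$-th power map, and let it act on both factors. It preserves $X$ and commutes with $\sigma$. So $\psi:=\gamma\sigma$ satisfies $\psi^jX=\sigma^jX$. The map $\psi$ is $k[t]$-linear and therefore preserves the generalized eigenspaces of $t$.

Let $y\in X$ lie in the generalized eigenspace for $\zeta\in k$, and let $X'$ be the $\Kb[t]$-module generated by all $\psi^jy$. As a submodule of $(\Kb[t]/a)^r$ it needs at most $r$ generators. So $X'/(t-\zeta)X'$ has dimension $\le r$, and it is spanned by the first $r$ iterates of $y$. By Nakayama's lemma these iterates generate $X'$. Hence $\psi^ry\in\sum_{j<r}\psi^jX$, as required.
\end{proof}

The ring $E\otimes_{\Fq}\Kb$ is a Dedekind domain, over which $M$ is projective of rank $r'$. Each $\Fq$-algebra homomorphism $\xi\colon E\to k$ defines a maximal ideal $\Fm_\xi$ of $E_k:=E\otimes_{\Fq}k$. Let $\nu_\xi$ be the largest integer with $\CP\subset\Fm_\xi^{\nu_\xi}M$. Almost all $\nu_\xi$ are zero.

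Extend $e$ to $E_k$ by $k$-linearity. For finite $w$, reduction of $e$ modulo $w$ is such a homomorphism $\xi(w)$. There is a number $l_w>0$ with $-\log|e(a)|_w=l_w\ord_{\xi(w)}(a)$ for all $a\in E_k$. With our normalization of the measure,
\begin{equation}\label{Mass}
\int_{\xi(w)=\xi}l_w\ =\ \frac1{[E:A]}\ =\ \frac{r'}r.
\end{equation}

Enlarge $S_0$ so that an $A$-basis of $E$ acts on $M$ by matrices that are integral outside $S_0$. By Theorem~\ref{Open} we may also assume that $\Gamma^\circ$ surjects onto $\GL_{r'}(E_\Fp)$ whenever $\Fp=\ker\xi(w)$ with $w\notin S_0$.

\begin{Prop}\label{Equi}
We have $\int_\fin(\mu_w-\nu_{\xi(w)}l_w)_+\le\eta n+O(1)$.
\end{Prop}

\begin{proof}
Fix a finite $w$. Write $\xi$, $\Fm$, $\nu$, $l$ for the associated data, and put $\Fp:=\ker\xi$ and $\Theta:=-\log|g_0(\theta)|_w$. All of these are unchanged when $w$ is moved by $\Gamma^\circ$, and $\int_\fin\Theta=\deg g_0\le m$. In view of \eqref{Params} it suffices to prove that
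\begin{equation}\label{LocalAverage}
\int_{\Gamma^\circ}\bigl(\mu_w(\gamma\CN_0)-\nu l\bigr)_+\,d\gamma\ \le\ \frac{7\Theta}{q-1}+O_w(1).
\end{equation}
Since $\mu_w(\gamma\CN_0)\le\Theta$, we may assume that $\nu l<\Theta$. As $\Theta$ is a multiple of $l$, we then have $(\nu+1)l\le\Theta$.

Let $s$ be the multiplicity of $\zeta:=\xi(t)$ in $g_0$. Let $a\in A$ be the $s$-th power of the minimal polynomial of $\zeta$, so that $|a(\theta)|_w=|\theta-\zeta|_w^s=q^{-\Theta}$. Let $W$ be the image of the constant classes of $M/aM$ in $M/(t-\zeta)^sM$. It is free of rank $r'$ over $E_k/(t-\zeta)^s$, and $\Gamma^\circ$ acts on its $\Fm$-primary part $W_\xi$ through $\GL_{r'}(E_\Fp)$.

We first bound representatives. Suppose that $\tau f\equiv f$ modulo $a$, where the coordinates of $f$ have degree $<\deg_ta$. Then
$$a(\theta)f^{(1)}\ \equiv\ \pm\frac{a(t)-a(\theta)}{t-\theta}\operatorname{adj}(\Phi)\,f\pmod a .$$
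Reduction modulo $a$ does not increase the Gauss norm, so $(q-1)\log|f|_w\le\Theta+O_w(1)$. Such classes span $W$ over $k$.

Choose $c=O_w(1)$, $c\ge0$, such that all torsion points have absolute value $\le q^c$. The elements of $E_k$ act on $M$ with norm at most $q^{O_w(1)}$. So there is a number $b>c$ with $b=\Theta/(q-1)+O_w(1)$ such that every element of $W$ has a representative in the $E_k$-module
$$\mathcal B\ :=\ \{f\in M\mid\log|a'f|_w\le b-c\text{ for all }a'\in E_k\}.$$
For $y\le\Theta-b$, let $W(y)\subset W$ consist of the classes whose representatives $f\in\mathcal B$ satisfy $|e(f)|_w\le q^{-y}$. The condition does not depend on the representative, and $W(y)$ is an $E_k$-submodule.

The inclusion $\phi[a]\subset\Kb$ is a linear combination of constant classes whose coefficients are torsion points. So the element $1\in M$ equals $\sum_jc_jf_j+(t-\zeta)^sf'$, where $|c_j|_w\le q^c$, the $f_j\in\mathcal B$ represent elements of $W$, and $|f'|_w\le q^b$. Consequently, $a'W\subset W(y)$ implies $|e(a')|_w\le q^{c-y}$. Choosing $a'\in E_k$ of order $j$ at $\Fm$ with $a'W=\Fm^jW_\xi$, we find that
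\begin{equation}\label{Proper}
\Fm^jW_\xi\not\subset W(y)\qquad\text{if}\quad jl+c<y\le\Theta-b.
\end{equation}

By Lemma~\ref{Zink} there is an element $z\in W$ in the image of $\CP\subset\CN_0$ whose component $z_\xi$ lies in $\Fm^\nu W_\xi\smallsetminus\Fm^{\nu+1}W_\xi$. Let $i\ge0$ be an integer, and suppose that
\begin{equation}\label{Event}
\mu_w(\gamma\CN_0)\ >\ (\nu+i)l+3b.
\end{equation}
Then $y:=(\nu+i)l+2b$ is at most $\Theta-b$. A representative of $\gamma z$ in $\mathcal B$ lies in $\gamma\CN_0$ after multiplication by $g_0/(t-\zeta)^s$, and this changes neither $|f|_w$ nor $|e(f)|_w$. So $\gamma z\in W(y)$.

By \eqref{Proper} and the elementary divisor theorem, $W(y)\cap W_\xi$ is killed by a surjective linear form $W_\xi\to E_k/\Fm^{\nu+i+1}$ that does not depend on $\gamma$. Its value on $\gamma z_\xi$ is an $E_\Fp$-linear function of the matrix by which $\gamma$ acts on $W_\xi$. On the full matrix ring over $E_\Fp$, this function attains a value of order exactly $\nu$, so its kernel has measure at most $q^{-i-1}$. The invertible matrices have measure at least $1/4$. Hence \eqref{Event} has probability at most $4q^{-i-1}$ for $w\notin S_0$, and $O(q^{-i})$ for $w\in S_0$.

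The left side of \eqref{LocalAverage} is therefore at most $3b+4l/(q-1)+O_w(1)$. Since $l\le\Theta$, this proves \eqref{LocalAverage}.
\end{proof}

\begin{Prop}\label{Endo}
There is a non-zero $a\in E$ with
$$\deg a\ \le\ m_1-\delta m/2\qquad\text{and}\qquad\int_\fin\bigl(\nu_{\xi(w)}l_w+\log|e(a)|_w\bigr)_+\ \le\ 2\eta n.$$
\end{Prop}

\begin{proof}
Put $\ell_2:=\lceil\eta^{-2}\rceil$ and take $j_1,\dots,j_{\ell_2}\in\{0,\dots,d_0-1\}$. Let $\CJ$ consist of $0,\dots,r-1$ and all $j_i+jd_0$ with $0\le j<r$. Every $f\in N_\CJ$ has degree $\le m_1$ and satisfies $\tau^{j_i}f\in\CP$. Now $\tau f\in\Fm_{\xi^q}^\nu M$ is equivalent to $f\in\Fm_\xi^\nu M$. So $f\in\mathfrak aM$, where $\mathfrak a\subset E_k$ is the ideal whose order at $\xi$ is the largest of the $\nu_{\xi'}$ with $\xi'=\xi^{q^{j_i}}$. Let $\deg\mathfrak a$ be its colength.

Fix an embedding of modules $M\hookrightarrow(E\otimes\Kb)^{r'}$. A non-zero coordinate of $f$ is divisible by $\mathfrak a$. Its norm to $\Kb[t]$ thus has degree at least $\deg\mathfrak a$ and at most $\deg f/r'+O(1)$. So the degrees of the non-zero elements of $N_\CJ$ lie between $r'\deg\mathfrak a-O(1)$ and $m_1$. Theorem~\ref{Key} gives
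\begin{equation}\label{DegA}
r'\deg\mathfrak a\ \le\ m_1-\delta m+O(1)\ \le\ m.
\end{equation}

Now choose the $j_i$ independently and uniformly at random. For a maximal ideal $\Fp\subset E$ and an integer $y\ge1$, let $\pi=\pi(\Fp,y)$ be the proportion of the $\xi$ with kernel $\Fp$ that satisfy $\nu_\xi\ge y$. As $\CP$ is stable under $\Aut(\Kb/L)$, the number $\nu_\xi$ is invariant under $\xi\mapsto\xi^{q^{d_0}}$. So the expectation of $\deg\mathfrak a$ is
$$\sum_{\Fp,\,y}\deg(\Fp)\bigl(1-(1-\pi)^{\ell_2}\bigr).$$
The last factor is at least $1-\eta$ if $\pi\ge\eta$. By concavity it is at least $\pi/(2\eta)$ if $\pi<\eta$.

Let $\mathfrak b\subset E$ be the ideal whose order at $\Fp$ is the number of $y$ with $\pi(\Fp,y)\ge\eta$. Then \eqref{DegA} implies
$$r'\deg\mathfrak b\ \le\ m_1-\delta m+2\eta m+O(1),\qquad \sum_\xi(\nu_\xi-\ord_\xi\mathfrak b)_+\ \le\ 2\eta m/r'.$$
Since the class group of $E$ is finite, $\mathfrak b$ contains an element $a\ne0$ with $\deg a=r'\dim_{\Fq}(E/aE)\le r'\deg\mathfrak b+O(1)$. By \eqref{Mass} it has both properties.
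\end{proof}

\section{The height bound and its consequences}

Take $a$ from Proposition~\ref{Endo}. Put $j:=\lfloor20\eta n\rfloor$ and $y_i:=\phi_t^i(a(\alpha))$. For $0\le i\le rj+r$ we have
\begin{equation}\label{Room}
\deg(\phi_t^{i+j}a)\ \le\ m_1-\delta m/2+2\delta m/5+r^2\ \le\ m_1 .
\end{equation}

\begin{Lem}\label{Rank}
The matrix with the rows $\bigl(\partial y_i,\,b_0(y_i),\dots,b_{rj-1}(y_i)\bigr)$ for $0\le i\le rj+r$ has rank $rj+1$.
\end{Lem}

\begin{proof}
Since $\alpha$ is not torsion, the $y_i$ are linearly independent over $\Fq$. So no non-zero element of $M_l$ vanishes on $l$ of them. A relation between the columns can therefore be written as $\partial y_i=f(y_i)$ with $f\in M_{rj}$. From $\partial y_{i+1}=\theta\,\partial y_i+(\partial\phi_t)(y_i)$ we see that $f\phi_t-\theta f-\partial\phi_t\in M_{rj+r}$ vanishes on $rj+r$ of the $y_i$. So it is zero. As $\phi_t$ is monic, we have $\deg\partial\phi_t<r$, and comparing degrees gives $f=0$. Hence $\partial\phi_t=0$, contrary to \eqref{NotPth}.
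\end{proof}

\begin{Thm}\label{Main}
Let $\phi$ be a Drinfeld $\Fq[t]$-module of rank $r$ and generic characteristic over a global function field $K$. Suppose that $0<\epsilon\le1$ and $q\ge(200\,r/\epsilon)^{80/\epsilon}$. Then there is a constant $c>0$ such that
$$\hh(\alpha)\ \ge\ c\,[K(\alpha):K]^{-1-\epsilon}$$
for every non-torsion point $\alpha\in\Kb$.
\end{Thm}

\begin{proof}
We first show that \eqref{Hyp} is impossible for large $n$. Let $\Delta\ne0$ be a maximal minor of the matrix in Lemma~\ref{Rank}, and expand it along the first column. By \eqref{Room} and Proposition~\ref{Norms}(b), evaluation at $y_i$ has norm at most $\Lambda_w$ on $M_{rj}$. So every cofactor has absolute value at most $\Lambda_w^{rj}\|b_0\wedge\dots\wedge b_{rj-1}\|_w$.

As $E$ is finitely generated over $A$, all $f\in E$ satisfy $|f|_w,|\nabla f|_w\le q^{O_w(1)}$. For finite $w$, Lemma~\ref{Deriv} thus gives
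$$\log|\partial y_i|_w\ \le\ \log\Lambda_w+\log^+(\beta_w|e(a)|_w)+O_w(1).$$
The middle term is at most the sum of the integrands in Propositions \ref{Resultant}, \ref{Equi} and~\ref{Endo}.

For infinite $w$ we use $\partial y_{i+j}=\theta^j\partial y_i+(\partial(\phi_t^j))(y_i)$, where $\partial(\phi_t^j)\in M_{rj}$. It shows that $\Delta$ is unchanged if each $\partial y_i$ is replaced by $\theta^{-j}\partial y_{i+j}$. By Lemma~\ref{Deriv}, \eqref{Markov} and \eqref{Room},
$$\log|\theta^{-j}\partial y_{i+j}|_w\ \le\ -j+\log\Lambda_w+\Xi_w+O(1).$$

The product formula for $\Delta$ now yields
$$0\ \le\ -j-\deg M_{rj}+(5+1+2)\,\eta n+O(1).$$
By Proposition~\ref{Norms}(d) we have $-\deg M_{rj}\le j/2+O(1)$. So the right side is at most $-2\eta n+O(1)$. This is a contradiction once $n\ge n_0$, where $n_0$ depends only on $\phi$, $K$ and $\epsilon$.

Finally, let $\alpha$ be any non-torsion point, of degree $d$. Let $n\ge n_0$ be minimal with $d\le q^{(1-4\delta)rn}$. Then the second inequality in \eqref{Hyp} fails. Since $1/(1-4\delta)<1+\epsilon$, this gives $\hh(\alpha)\ge c\,d^{-1-\epsilon}$.
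\end{proof}

A Drinfeld module with any other coefficient ring has the same torsion points and the same canonical height as its restriction to a subring $\Fq[t]$. So the theorem applies to it, with $r$ the rank of the restriction.

Define the \emph{Lehmer exponent} of $\phi$ as the infimum of the $\sigma$ for which $\hh(\alpha)\,[K(\alpha):K]^\sigma$ is bounded away from zero on non-torsion points.

\begin{Cor}\label{Exponent}
For fixed $r$ and large $q$, the Lehmer exponent of every $\phi$ of rank $r$ lies between $1$ and $1+80\ln(200\,r\ln q)/\ln q$.
\end{Cor}

\begin{proof}
The $t^n$-division points of a fixed non-torsion point give the lower bound. The number $\epsilon:=80\ln(200\,r\ln q)/\ln q$ satisfies $1/\epsilon\le\ln q$, and hence \eqref{BigQ}.
\end{proof}

In Kummer theory, local or global, the size of the Galois image is governed by the index of a module in its saturation; see \cite[\S7]{MP} and \cite{Pi}. In rank one the theorem bounds this index uniformly over all finite extensions of $K$.

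\begin{Cor}\label{Saturation}
Under the hypotheses of Theorem~\ref{Main} there is a constant $C$ with the following property. For every finite extension $L/K$ and every non-torsion $y\in L$, the module $Ay$ has index at most
$$C\,\bigl([L:K]^{1+\epsilon}\,\hh(y)\bigr)^{1/r}$$
in its saturation in $\phi(L)/\phi(L)_{\rm tor}$.
\end{Cor}

\begin{proof}
A finitely generated module between $Ay$ and its saturation is generated by one point $\alpha$, with $\phi_a(\alpha)\equiv y$ modulo torsion for some $a\in A$. The index of $Ay$ in it is $q^{\deg_ta}$, and $\hh(\alpha)=q^{-r\deg_ta}\,\hh(y)$. Apply Theorem~\ref{Main} to $\alpha$.
\end{proof}

\begin{Rem}
The essential use of \eqref{BigQ} is in Theorem~\ref{Key}. Proposition~\ref{Cones}(c) is informative only for $\lambda>q^{4\delta-1}$, while Proposition~\ref{Slope} needs $q\lambda$ to be large. Thus $q^\delta$ must be large, and treating all $\epsilon>0$ for a fixed $q$ would require a further idea.
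\end{Rem}

\end{document}
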